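\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}

\newcommand{\Ac}{{\mathcal A}}
\newcommand{\Bc}{{\mathcal B}}
\newcommand{\Gc}{{\mathcal G}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\Kc}{{\mathcal K}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\Mc}{{\mathcal M}}
\newcommand{\Nc}{{\mathcal N}}
\newcommand{\Ex}{{\mathbb E}}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Mirsky's theorem and the radical of a CSL algebra]
      {Mirsky's theorem and the radical of a CSL algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}


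\begin{abstract}
We prove Hopenwasser's conjecture that the Jacobson radical of every CSL
algebra is its Ringrose ideal. This follows from a min-max formula for the
distance to the radical, valid in every weak* closed operator algebra that
contains a masa. The formula is a metric version of Mirsky's theorem on
chains and antichains.
\end{abstract}

\maketitle

A {\it commutative subspace lattice}, or {\it CSL}, is a strongly closed
lattice $\Lc$ of commuting orthogonal projections on a Hilbert space $\Hc$
which contains $0$ and $I$. The {\it CSL algebra} $\Alg\Lc$ consists of the
bounded operators that leave the range of each of these projections invariant.
It is a {\it nest algebra} if $\Lc$ is totally ordered. The (Jacobson)
{\it radical} $\rad\Ac$ of a unital Banach algebra $\Ac$ is the set of
$T \in \Ac$ such that $AT$ is quasinilpotent for all $A \in \Ac$.

There is one evident way for an operator to belong to the radical of
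$\Alg\Lc$. A finite chain $0 = P_0 \leq \cdots \leq P_k = I$ in $\Lc$ puts the
whole algebra in block upper triangular form, and the operators whose diagonal
blocks vanish make up a nilpotent ideal. The norm closure of the union of these
ideals is the {\it Ringrose ideal}. (One gets the same ideal from finite
sublattices, since the atoms of a finite sublattice are the gaps in any of its
maximal chains.) Ringrose \cite{R} proved in 1965 that for a nest algebra this
is the entire radical. The conjecture that the same is true of every CSL
algebra goes back to Hopenwasser's 1976 paper \cite{H1}; see also \cite{HL}.
The strongest earlier result I know of is due to Davidson and Orr \cite{DO}.
They proved the conjecture for lattices generated by two commuting nests, and
they reduced the completely distributive case to a combinatorial problem.

I will prove the conjecture in general (Corollary \ref{hop}). Nothing is
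assumed about the width of the lattice, its distributivity properties, or the
dimension of $\Hc$.

The approach comes from Weaver's paper \cite{W} on ``quantum posets''. There an
operator algebra is treated as an order relation and is analyzed through its
{\it subquotients}, that is, its compressions to semi-invariant subspaces.
Nilpotent matrix algebras are the strict orders, and they satisfy a version of
Mirsky's theorem: the length of the longest chain of vectors equals the least
number of zero subquotients into which the space can be cut, in order. Radicals
of CSL algebras are not considered in \cite{W}. But Hopenwasser's conjecture
asserts just this kind of duality, with ``small'' in place of ``zero'', and
that suggests looking for an exact min-max theorem behind it.

There is one. The main result, Theorem \ref{mainthm}, states that
$$\max_{A \in \Ac,\ \|A\| \leq 1} \rho(AT) = \dist(T, \rad\Ac)
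= \inf\, \max_i \|(P_i - P_{i-1})T(P_i - P_{i-1})\|$$
for every $T \in \Ac$, where $\rho$ is the spectral radius and the infimum is
over finite chains of invariant projections running from $0$ to $I$. Here
$\Ac$ can be any weak* closed algebra which contains a maximal abelian
self-adjoint algebra (masa); it does not have to be reflexive. There is also a
version with a bound on the length of the chain which does not depend on
$\Ac$ (Corollary \ref{uniform}).

A minimax argument gives either a good chain of projections or a mixed state
which $T$ hardly moves down the order. The real work is to get from this mixed
state to a single vector. That is done in Theorem \ref{purify} by running a
random walk in $\Hc$ and freezing it on a growing invariant subspace.

Some conventions. Hilbert spaces are complex, projections are orthogonal, and
$P^\perp = I - P$. From Section 2 on, except in Examples \ref{normex} and
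\ref{masaex}, $\Ac \subseteq \Bc(\Hc)$ is a weak* closed algebra containing a
masa $\Mc$. We identify $\Hc$ with $L^2(X)$ and $\Mc$ with $L^\infty(X)$,
where $X$ is a disjoint union of finite measure spaces, and we identify
projections in $\Mc$ with subsets of $X$. Countably infinite direct sums of
copies of $\Hc$ and of an operator $A$ are written $\Hc^{(\infty)}$ and
$A^{(\infty)}$.

\section{Chains and antichains}

Mirsky's theorem \cite{M} says that a finite poset whose longest chain has $k$
elements can be partitioned into $k$ antichains. To prove it, let $h(x)$ be the
length of the longest chain with top element $x$. This height function is
strictly increasing, so its level sets are antichains.

In Weaver's version (\cite{W}, Theorem 6.5) the poset is replaced by a
nilpotent algebra $\Nc \subset M_n$. A chain is a sequence of nonzero vectors
with $v_{i+1} \in \Nc v_i$. An antichain is the range of a projection $E$ with
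$E\Nc E = \{0\}$, and a decomposition $I = E_1 + \cdots + E_k$ into antichains
is ordered if each partial sum is invariant. The greatest length of a chain
then equals the least size of an ordered partition into antichains.

We want to take norms into account. Fix an element $T$ of an algebra $\Ac$,
and regard an application of $T$ as one step down the order, while contractions
in $\Ac$ can be applied free of charge. The chains are now the sequences
$v, ATv, (AT)^2v, \ldots$, and the question is how slowly they can decay. The
other ingredients change as shown in Table 1.
\begin{table}[ht]
\centering
\begin{tabular}{c|c}
finite poset&$T \in \Ac$, $\|T\| \leq 1$\\
\hline
upper set&co-invariant projection\\
convex set&semi-invariant projection $E$\\
antichain&$\|ETE\|$ is small\\
long chain&$\|(AT)^n\|$ is large\\
height function&$A^*hA \leq \|A\|^2h$ and $h - T^*hT \geq \epsilon I$\\[1ex]
\end{tabular}
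\caption{A metric reading of Mirsky's theorem}
\end{table}

Cutting along the level sets of a height function works as before. What we
lose is the definition of $h$ in terms of longest chains, because a vector can
be spread over many incomparable points and the contributions of different
chains can cancel. So $h$ will have to be found by duality.

\section{Subquotients and ordered partitions}

\begin{defi}
A projection $U$ is {\it upper} if $UA = UAU$ for all $A \in \Ac$, i.e., if
$U^\perp$ is invariant. An {\it interval} is a projection $E = U - U'$ where
$U' \leq U$ are upper. The corresponding {\it subquotient} is $E\Ac E$, acting
on $E\Hc$. An {\it ordered partition} of {\it size} $k$ is a sequence of
intervals $E_i = U_{i-1} - U_i$, $1 \leq i \leq k$, where
$I = U_0 \geq \cdots \geq U_k = 0$ are upper. Some of the $E_i$ may be zero.
\end{defi}

An upper projection commutes with $\Mc$ and therefore belongs to $\Mc$.
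Arbitrary joins and meets of upper projections are upper. The next proposition
says that our standing hypothesis is hereditary; compare Proposition 2.2 of
\cite{W}.

\begin{prop}\label{hered}
Let $E$ be an interval. Then $A \mapsto EAE$ is a homomorphism on $\Ac$, and
$E\Ac E \subseteq \Ac$ is a weak* closed algebra on $E\Hc$ containing the masa
$\Mc E$. Its upper projections are the projections $VE$ with $V$ upper for
$\Ac$, and its intervals are intervals for $\Ac$.
\end{prop}

\begin{proof}
Write $E = U - U'$. For $A, B \in \Ac$ we have $EAU^\perp = 0$ and $U'BE = 0$,
so $EABE = EAEBE$. Since $E \in \Mc$, we have
$E\Ac E = \{A \in \Ac: A = EAE\}$, which is weak* closed. If $V$ is upper then
$VEA(E - VE) = 0$, so $VE$ is upper for $E\Ac E$. Conversely, if $W \leq E$ is
upper for $E\Ac E$, then
$$(U' + W)A(U' + W)^\perp = WAU^\perp + WA(E - W) = 0$$
for all $A \in \Ac$. Thus $U' + W$ is upper and $W = (U' + W)E$. The last
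assertion follows by taking differences.
\end{proof}

\begin{defi}
For $T \in \Ac$ let $\delta(T) = \inf \max_i \|E_iTE_i\|$, the infimum being
taken over all ordered partitions. If $E$ is an interval, let $\delta_E(T)$ be
the same quantity computed for $ETE$ in the subquotient $E\Ac E$.
\end{defi}

\begin{prop}\label{maxprop}
If $(E_1, \ldots, E_k)$ is an ordered partition then
$\delta(T) = \max_i \delta_{E_i}(T)$.
\end{prop}

\begin{proof}
By Proposition \ref{hered} and its proof, ordered partitions of the
subquotients $E_i\Ac E_i$ concatenate to an ordered partition for $\Ac$. This
gives $\leq$. Multiplying an ordered partition for $\Ac$ by $E_i$ produces an
ordered partition for $E_i\Ac E_i$ without increasing the norms of the blocks.
This gives $\geq$.
\end{proof}

Like the classical theorem, ours has an easy direction.

\begin{prop}\label{easy}
If $A, T \in \Ac$ and $\|A\| \leq 1$ then
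$\rho(AT) \leq \dist(T, \rad\Ac) \leq \delta(T)$.
\end{prop}

\begin{proof}
Adding an element of the radical does not change the spectrum in $\Ac$. So
$\rho(AT) = \rho(A(T - R)) \leq \|T - R\|$ for all $R \in \rad\Ac$.

Given an ordered partition $(E_1, \ldots, E_k)$, let $\Nc$ be the set of
$S \in \Ac$ with $E_iSE_i = 0$ for all $i$. It is an ideal by Proposition
\ref{hered}, and its elements are strictly block upper triangular, so
$\Nc^k = \{0\}$ and $\Nc \subseteq \rad\Ac$. As $T - \sum E_iTE_i \in \Nc$, we
get $\dist(T, \rad\Ac) \leq \max_i\|E_iTE_i\|$.
\end{proof}

\section{Basic facts}

This section collects the tools that will be needed. They are known or
elementary. I include proofs because we need them without assuming reflexivity
or separability. The first is a way of recognizing increasing functions, and
goes back to Arveson \cite{A2}.

\begin{lemma}\label{level}
Let $h \in \Bc(\Hc)$ be positive and suppose $A^*hA \leq \|A\|^2h$ for all
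$A \in \Ac$. Then $h \in \Mc$, and $1_{\{h > t\}}$ is upper for all $t \geq 0$.
Every upper projection satisfies the hypothesis.
\end{lemma}

\begin{proof}
Applying the hypothesis to a unitary in $\Mc$ and to its inverse shows that $h$
commutes with $\Mc$, so $h \in \Mc$. Let $A \in \Ac$ and $s > t$, and put
$B = 1_{\{h \geq s\}}A1_{\{h \leq t\}} \in \Ac$. For $v$ supported on
$\{h \leq t\}$ we have
$$s\|Bv\|^2 \leq \langle hBv, Bv\rangle \leq \|B\|^2\langle hv,v\rangle
\leq t\|B\|^2\|v\|^2.$$
Hence $s\|B\|^2 \leq t\|B\|^2$ and $B = 0$. Now let $s$ decrease to $t$.
Finally, if $U$ is upper then $A^*UA = UA^*UAU \leq \|A\|^2U$.
\end{proof}

\begin{lemma}\label{module}
Let $\Gc \subseteq \Hc^{(\infty)}$ be a closed subspace which is invariant for
every $A^{(\infty)}$ with $A \in \Ac$, and let $\pi: \Gc \to \Hc$ be a bounded
operator with $\pi A^{(\infty)}|_\Gc = A\pi$ for all $A \in \Ac$. Then
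$h = \pi\pi^*$ belongs to $\Mc$, and $1_{\{h \leq t\}}$ is upper for all
$t \geq 0$.
\end{lemma}

\begin{proof}
With $A_0 = A^{(\infty)}|_\Gc$ we have
$AhA^* = \pi A_0A_0^*\pi^* \leq \|A\|^2h$. Apply Lemma \ref{level} to the
algebra $\Ac^*$, whose upper projections are the complements of those of $\Ac$.
\end{proof}

Call a nonzero interval $G$ an {\it atom} if $UG$ is $0$ or $G$ for every
upper $U$. The next result is the weak* form of Arveson's density theorem
\cite{A1, A2}. In the language of \cite{W}, it says that the subquotient at an
atom is full.

\begin{prop}\label{full}
If $G$ is an atom then $G\Ac G = \Bc(G\Hc)$.
\end{prop}

\begin{proof}
By Proposition \ref{hered} we may assume $G = I$. Suppose a weak* continuous
functional $B \mapsto \langle B^{(\infty)}x,y\rangle$ annihilates $\Ac$. Let
$\Gc$ be the closure of $\{A^{(\infty)}x: A \in \Ac\}$ and let
$\pi_i: \Gc \to \Hc$ be the coordinate maps. The only upper projections are $0$
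and $I$, so by Lemma \ref{module} the operator $\pi\pi^*$ is scalar whenever
$\pi = \pi_i + \lambda\pi_j$. By polarization every $\pi_i\pi_j^*$ is scalar.
These are the matrix entries of the projection onto $\Gc$, so $\Gc$ is
invariant for $B^{(\infty)}$ for all $B \in \Bc(\Hc)$. Since $x \in \Gc$ and
$y \perp \Gc$, the functional is zero. Thus $\Ac = \Bc(\Hc)$.
\end{proof}

We also need to know when one vector can be moved to another. For nest
algebras the answer is due to Lance \cite{L}, and for CSL algebras to
Hopenwasser \cite{H2}.

\begin{prop}\label{interp}
Let $\xi, \eta \in \Hc$ satisfy $\|U\eta\| \leq \|U\xi\|$ for all upper $U$.
Then $A\xi = \eta$ for some contraction $A \in \Ac$.
\end{prop}

\begin{proof}
The set $\{A\xi: A \in \Ac, \|A\| \leq 1\}$ is weakly compact and absolutely
convex. If it does not contain $\eta$, then there is a vector $\zeta$ such that
$|\langle \eta,\zeta\rangle| > 1$ and the functional
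$A \mapsto \langle A\xi,\zeta\rangle$ has norm less than $1$ on $\Ac$. The
predual of $\Ac$ is isometrically a quotient of the trace class, so we can find
$x,y \in \Hc^{(\infty)}$ of norm at most $1$ with
$\langle A\xi,\zeta\rangle = \langle A^{(\infty)}x,y\rangle$ for all
$A \in \Ac$.

Fix $s > 0$. Let $\Gc \subseteq \Hc \oplus \Hc^{(\infty)}$ be the closure of
$\{(sA\xi, A^{(\infty)}x): A \in \Ac\}$, let $\pi: \Gc \to \Hc$ be the first
coordinate map, and put $h = \pi\pi^*$ and $z_0 = (s\xi, x)$. For $a > 0$ we
have
$$(h + a)^{-1} = \int_0^\infty 1_{\{h \leq t\}}\, \frac{dt}{(t+a)^2}.$$
So Lemma \ref{module} and the hypothesis give
$$\|(h+a)^{-1/2}s\eta\| \leq \|(h+a)^{-1/2}s\xi\|
= \|(h+a)^{-1/2}\pi z_0\| \leq \|z_0\|.$$
It follows that $z_a = \pi^*(h+a)^{-1}s\eta \in \Gc$ satisfies
$\|z_a\| \leq \|z_0\|$ and
$$\|s\eta - \pi z_a\| = \|a(h+a)^{-1}s\eta\| \leq \sqrt{a}\,\|z_0\|.$$
A weak cluster point as $a \to 0$ is an element $(s\eta, x')$ of $\Gc$ with
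$\|x'\| \leq \|z_0\|$. Every $(v,w) \in \Gc$ satisfies
$\langle v,\zeta\rangle = s\langle w,y\rangle$, and therefore
$$|\langle\eta,\zeta\rangle| = |\langle x',y\rangle|
\leq (s^2\|\xi\|^2 + 1)^{1/2}.$$
For small $s$ this is a contradiction.
\end{proof}

The following lemma is proved like the Hahn decomposition theorem.

\begin{lemma}\label{hahn}
Let $f \in L^1(X)$ be real, let $m(Q) = \int_Q f$, and let $W$ be upper. Then
$m$ attains a maximum on the set of upper projections $U \leq W$.
\end{lemma}

\begin{proof}
Let $M$ be the supremum. If $U, V \leq W$ are upper then $m(UV) \leq M$ and
$m(U \vee V) = m(U) + m(V) - m(UV)$, so
$$M - m(U \vee V) \leq (M - m(U)) + (M - m(V)).$$
Choose upper $U_n \leq W$ with $m(U_n) \geq M - 2^{-n}$. Then
$V_n = \bigvee_{j \geq n}U_j$ satisfies $m(V_n) \geq M - 2^{1-n}$, and so
$m(\bigwedge V_n) = M$.
\end{proof}

Lastly, a contraction which removes little mass from an upper set must almost
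commute with it.

\begin{lemma}\label{commut}
If $T \in \Ac$ is a contraction, $U$ is upper, and $v \in \Hc$, then
$$\|(TU - UT)v\|^2 \leq \|Uv\|^2 - \|UTv\|^2.$$
\end{lemma}

\begin{proof}
Since $UT = UTU$, the left side is
$\|U^\perp TUv\|^2 = \|TUv\|^2 - \|UTv\|^2$.
\end{proof}

\section{Three examples}

The first example is a case in which the classical proof of Mirsky's theorem
suffices.

\begin{exam}
Let $\preceq$ be a partial order on $\{1, \ldots, n\}$ and let $\Ac$ be the
span of the matrix units $e_{ij}$ with $i \preceq j$. Let
$T = \sum_a e_{i_aj_a}$, where $i_a \prec j_a$, the $i_a$ are distinct, and the
$j_a$ are distinct. Order the indices by setting $a < b$ if $j_a \preceq i_b$,
and let $l$ be the length of the longest chain of indices. Then
$(AT)^{l+1} = 0$ for all $A \in \Ac$, and a partial isometry $A$ which links up
the terms of a longest chain has $\|(AT)^l\| = 1$. Now let $h(x)$ be the length
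of the longest chain of indices $a$ with $j_a \preceq x$. This function is
increasing and $h(i_a) < h(j_a)$, so its level sets form an ordered partition
of size $l + 1$ on which $T$ has zero diagonal blocks.
\end{exam}

In general the positions of the nonzero entries of $T$ tell us very little.
For instance, the $n \times n$ matrix with $1/n$ in every position above the
diagonal has the largest possible nilpotency index, but cutting
$\{1, \ldots, n\}$ into $k$ nearly equal segments leaves diagonal blocks of
norm at most $1/k$.

The other two examples show that neither of our hypotheses on $\Ac$ can simply
be dropped. In both, $\delta$ is defined from chains of invariant projections
as before.

\begin{exam}\label{normex}
On $l^2(\mathbb{N})$ let $\Mc$ be the diagonal operators, let $\Kc$ be the
compact strictly upper triangular operators, and let $T = \sum e_{2n-1,2n}$.
We have $T\Mc = \Mc T$ and $T^2 = 0$, so the norm closure $\Ac$ of
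$\Mc + \Mc T + \Kc$ is an algebra. For $A \in \Ac$ the operator $(AT)^2$ lies
in $\Kc$ and hence is quasinilpotent. Thus $T \in \rad\Ac$. But every nonzero
upper projection corresponds to a tail of $\mathbb{N}$, so $\delta(T) = 1$.
Norm closure is therefore not enough.
\end{exam}

\begin{exam}\label{masaex}
It is shown in \cite{O} that there is a nonzero quasinilpotent operator $T$ on
a separable Hilbert space whose commutant $\Ac$ has no nontrivial closed
invariant subspaces. This algebra is weak* closed, and $T \in \rad\Ac$ because
$T$ is central. But $\delta(T) = \|T\|$.
\end{exam}

\section{Mixed states and pure states}

Suppose a contraction $T \in \Ac$ removes very little of the mass of some mixed
state from any upper set. We want a vector which $T$ moves so little that a
contraction in $\Ac$ can move it back. A random sample from the state behaves
well for any one upper set, but there may be far too many upper sets to control
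at once.

The remedy is to build the vector out of many small independent samples. At
each stage we locate the upper set on which the hypothesis of Proposition
\ref{interp} fails most badly, and we add the next sample only there. This set
is chosen before the sample is drawn, so $T$ almost commutes with it on that
sample. At each point of $X$ the result is a stopped random walk, much as in
Skorokhod embedding.

\begin{theo}\label{purify}
For every $\gamma > 0$ there is a positive integer $s$, depending only on
$\gamma$, with the following property. Let $T \in \Ac$ be a contraction, and
suppose $v_1, \ldots, v_d \in \Hc$ satisfy $\sum\|v_i\|^2 = 1$ and
$$\sum_{i=1}^d \big(\|Uv_i\|^2 - \|UTv_i\|^2\big) \leq \frac{1}{s}$$
for all upper $U$. Then there are a contraction $A \in \Ac$ and a unit vector
$\eta$ with $\|AT\eta - \eta\| \leq \gamma$.
\end{theo}

\begin{proof}
We start with the constants. Choose $0 < r < 1$ so that
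$(1 - r) + 3\sqrt{1 - r^2} \leq \gamma$, let $B = 4/(1-r)^2$, and fix an integer
$J \geq 16B$. Let $s_0 = 0$, choose integers $s_{j+1} \geq 768B(1 + s_j)^2$ for
$0 \leq j < J$, and set $s = s_J$.

Given $T$ and the $v_i$, put $p = \sum|v_i|^2 \in L^1(X)$ and
$$\mu(U) = \sum\|Uv_i\|^2 = \int_U p, \qquad \nu(U) = \sum\|UTv_i\|^2.$$
For upper $U$, Lemma \ref{commut} and the hypothesis give
\begin{equation}\label{small}
0 \leq \sum\|(TU - UT)v_i\|^2 \leq \mu(U) - \nu(U) \leq 1/s.
\end{equation}

Let $t = 1/(4\sqrt{d})$. The walk will have $16ds$ steps, so that every time
$n$ under consideration satisfies $nt^2 \leq s$. Let $g_0, g_1, \ldots$ be
independent copies of $\sum \pm v_i$, with independent uniform signs. The
underlying probability space is finite. Set $\eta_0 = \sqrt{p}$, $\xi_0 = 0$,
and $U_0 = I$, and recursively define
$$\eta_{k+1} = \eta_k + tU_kg_k, \qquad \xi_{k+1} = \xi_k + tU_kTg_k.$$
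Here, writing
$$m_k(Q) = r^2\|Q\eta_k\|^2 - \|Q\xi_k\|^2$$
for projections $Q \in \Mc$, we use Lemma \ref{hahn} to choose $U_{k+1}$ so as
to maximize $m_{k+1}$ among the upper projections below $U_k$. The choice is
made so that $U_k$, like $\eta_k$ and $\xi_k$, depends only on
$g_0, \ldots, g_{k-1}$. Note that $U_0$ maximizes $m_0$.

Two inequalities hold for every outcome and every $n$. The first is
\begin{equation}\label{frozen}
r\|VU_n^\perp\eta_n\| \leq \|VU_n^\perp\xi_n\|
\qquad\mbox{for all upper }V,
\end{equation}
that is, $m_n(VU_n^\perp) \leq 0$. This is trivial for $n = 0$. Since $m_{k+1}$
agrees with $m_k$ below $U_k^\perp$, we have
$$m_{k+1}(VU_{k+1}^\perp) = m_k(VU_k^\perp)
+ \big(m_{k+1}(U_{k+1} \vee VU_k) - m_{k+1}(U_{k+1})\big).$$
The term in parentheses is at most zero by the choice of $U_{k+1}$, so
(\ref{frozen}) follows by induction.

The second inequality goes the other way:
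\begin{equation}\label{overshoot}
\|\xi_n\| \leq r\|\eta_n\| + 1/2.
\end{equation}
To see this, let $D_k = U_k - U_{k+1}$ for $k < n$ and $D_n = U_n$. These
projections sum to $I$. Comparing $U_k$ with $U_{k+1}$, and $U_n$ with $0$,
shows that $m_k(D_k) \geq 0$ for all $k \leq n$. Hence
$\tilde\eta = \sum D_k\eta_k$ and $\tilde\xi = \sum D_k\xi_k$ satisfy
$\|\tilde\xi\| \leq r\|\tilde\eta\|$. On $D_k$ nothing changes after time
$k+1$, so $\eta_n - \tilde\eta = t\sum_{k<n}D_kg_k$ and
$$\|\eta_n - \tilde\eta\|^2 \leq t^2d\sum_{k<n}\sum_i\|D_kv_i\|^2
\leq t^2d = 1/16.$$
The same computation with $Tv_i$ in place of $v_i$ gives
$\|\xi_n - \tilde\xi\| \leq 1/4$, and (\ref{overshoot}) follows.

Now we take expectations. The increments of $\eta_k$ and $\xi_k$ have
conditional mean zero, so
$$b_n := \Ex\|\eta_n\|^2 = 1 + t^2\sum_{k<n}\Ex\,\mu(U_k), \qquad
\Ex\|\xi_n\|^2 = t^2\sum_{k<n}\Ex\,\nu(U_k).$$
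By (\ref{small}), therefore,
\begin{equation}\label{energy}
b_n - 2 \leq \Ex\|\xi_n\|^2 \leq b_n - 1.
\end{equation}
In the same way, from
$T\eta_n - \xi_n = T\eta_0 + t\sum_{k<n}(TU_k - U_kT)g_k$ we obtain
\begin{equation}\label{error}
\Ex\|T\eta_n - \xi_n\|^2 \leq 1 + nt^2/s \leq 2.
\end{equation}
Combining (\ref{overshoot}) and (\ref{energy}) yields
$\sqrt{b_n} \leq \sqrt{2} + r\sqrt{b_n} + 1/2$, and hence $b_n \leq B$ for all
$n$.

Next we find a time at which little mass remains unfrozen. The sequence
$(b_n)$ is nondecreasing, so there is a $j < J$ such that $n = 16ds_j$ and
$N = 16ds_{j+1}$ satisfy
\begin{equation}\label{pigeon}
\Ex\|\eta_N - \eta_n\|^2 = b_N - b_n \leq B/J \leq 1/16.
\end{equation}
Since the $U_k$ decrease, the formula for $b_N$ also shows that
$\Ex\,\mu(U_N) \leq B/s_{j+1}$. For almost every $x \in X$, the sequence
$\eta_k(x)$ is the random walk $S_k = \sqrt{p(x)} + t\sum_{l<k}g_l(x)$, stopped
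at the first $k$ for which $x \notin U_k$. This is a stopping time and $|S_k|^4$
is a submartingale. Thus
$$\Ex|\eta_n(x)|^4 \leq \Ex|S_n|^4 \leq 3(1 + s_j)^2p(x)^2,$$
by the standard estimate $\Ex|a_0 + \sum\pm a_i|^4 \leq
3(|a_0|^2 + \sum|a_i|^2)^2$. The Cauchy--Schwarz inequality now gives
$$\Ex\|U_N\eta_n\|^2 \leq \big(\Ex\,\mu(U_N)\big)^{1/2}
\Big(\Ex\int_{\{p > 0\}}\frac{|\eta_n|^4}{p}\Big)^{1/2}
\leq \Big(\frac{3B(1+s_j)^2}{s_{j+1}}\Big)^{1/2} \leq \frac{1}{16}.$$
Together with (\ref{pigeon}), this shows that
\begin{equation}\label{live}
\Ex\|U_N\eta_N\|^2 \leq 1/4.
\end{equation}

From here on write $\eta, \xi, U, b$ for $\eta_N, \xi_N, U_N, b_N$. Taking
$V = I$ in (\ref{frozen}) and using (\ref{energy}) and (\ref{live}), we get
$r^2(b - 1/4) \leq b - 1$, so that $(1 - r^2)b \geq 3/4$. By (\ref{error}) and
(\ref{live}),
$$\Ex\big(\|T\eta - \xi\| + \|U\eta\|\big)^2 \leq (\sqrt{2} + 1/2)^2
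< 9(1 - r^2)\,\Ex\|\eta\|^2.$$
So for some outcome
$$\|T\eta - \xi\| + \|U\eta\| < 3\sqrt{1 - r^2}\,\|\eta\|,$$
and in particular $\eta \neq 0$. Fix this outcome. By (\ref{frozen}) and
Proposition \ref{interp} there is a contraction $A \in \Ac$ with
$A\xi = rU^\perp\eta$. Then
$$\|AT\eta - \eta\| \leq \|T\eta - \xi\| + \|U\eta\| + (1-r)\|\eta\|
\leq \gamma\|\eta\|,$$
and it only remains to normalize $\eta$.
\end{proof}

When there is no such mixed state there is a height function. This step is of
a familiar type; similar separation arguments produce the scaling operators of
robust control theory (cf.\ \cite{MT}). We use Fan's minimax theorem \cite{F}
in the following form. If $C$ is a compact convex set, $S$ is a convex set, and
$f: C \times S \to \mathbb{R}$ is affine in each variable and continuous in the
first, then $\max_C\inf_S f = \inf_S\max_C f$.

\begin{theo}\label{dichotomy}
For every $\gamma > 0$ there is a positive integer $k$, depending only on
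$\gamma$, such that every contraction $T \in \Ac$ satisfies at least one of the
following:
\smallskip

{\narrower{
\noindent (i) there is an ordered partition $(E_1, \ldots, E_k)$ with
$\|E_iTE_i\|^2 \leq 1 - 1/k$ for all $i$

\noindent (ii) there are a contraction $A \in \Ac$ and a unit vector $\eta$ with
$\|AT\eta - \eta\| \leq \gamma$.

}}
\end{theo}

\begin{proof}
Take $s$ from Theorem \ref{purify}, let $k = 2s$, and suppose (ii) fails. Let
$C$ be the set of $h$ with $0 \leq h \leq I$ and $A^*hA \leq \|A\|^2h$ for all
$A \in \Ac$. It is convex and weak* compact, and it contains the upper
projections. Let $S$ be the set of positive finite rank operators of trace $1$,
and put $f(h,\sigma) = \tr(\sigma(h - T^*hT))$.

Each $\sigma \in S$ has the form $\sum\langle\cdot,v_i\rangle v_i$ with
$\sum\|v_i\|^2 = 1$, so by Theorem \ref{purify} some upper $U$ has
$f(U,\sigma) > 2/k$. The minimax theorem then provides a single $h \in C$ with
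$$h - T^*hT \geq \frac{2}{k}I.$$
In particular $\frac{2}{k}I \leq h \leq I$. By Lemma \ref{level} the projections
$E_i = 1_{\{(i-1)/k < h \leq i/k\}}$, $1 \leq i \leq k$, form an ordered
partition, with $E_1 = 0$. If $i \geq 2$ and $v \in E_i\Hc$ is a unit vector
then
$$\frac{i-1}{k}\|E_iTv\|^2 \leq \langle hTv,Tv\rangle
\leq \langle hv,v\rangle - \frac{2}{k} \leq \frac{i-2}{k}.$$
Thus $\|E_iTE_i\|^2 \leq (i-2)/(i-1) \leq 1 - 1/k$.
\end{proof}

Because $k$ does not depend on the algebra, we can apply this theorem again to
each subquotient. The outcome is a Mirsky theorem with uniform bounds. It
already has content for the matrix algebras of finite posets, where the point
is that $K$ does not depend on the size or the width of the poset.

\begin{coro}\label{uniform}
Let $n \geq 1$ and $0 \leq \alpha < \beta$. There is a number $K$, depending
only on $n$, $\alpha$, and $\beta$, with the following property. If
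$T \in \Ac$ is a contraction and $\|(AT)^n\| \leq \alpha^n$ for all
contractions $A \in \Ac$, then there is an ordered partition of size at most
$K$ with $\|E_iTE_i\| \leq \beta$ for all $i$.
\end{coro}

\begin{proof}
Choose $\gamma > 0$ with $\beta^n(1 - n\gamma) > \alpha^n$ and take $k$ from
Theorem \ref{dichotomy}. Let $E$ be an interval with $a = \|ETE\| > \beta$. If
(ii) held for $a^{-1}ETE$ in $E\Ac E$, then some contraction $A \in E\Ac E$
would satisfy
$$\|(AT)^n\| \geq \|(AETE)^n\| \geq a^n(1 - n\gamma) > \alpha^n.$$
So (i) holds instead, and $E$ can be cut into $k$ intervals on which the norm
is at most $a(1 - 1/k)^{1/2}$. Start with $I$, and in each round cut every
interval on which the norm exceeds $\beta$. If $(1 - 1/k)^{l/2} \leq \beta$
then $l$ rounds suffice, and we can take $K = k^l$.
\end{proof}

\section{The radical}

The contraction in Theorem \ref{dichotomy} (ii) depends on $\gamma$, whereas
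a lower bound on a spectral radius requires a single operator. We will get one
by placing the contractions for different values of $\gamma$ on disjoint
intervals. The only obstruction to this is a full subquotient.

\begin{defi}
Say that $T \in \Ac$ is {\it $\gamma$-recurrent} on an interval $F$ if there are
a contraction $A \in F\Ac F$ and a unit vector $\eta \in F\Hc$ with
$\|AT\eta - \eta\| \leq \gamma$.
\end{defi}

\begin{lemma}\label{split}
Let $T \in \Ac$ satisfy $\delta(T) = 1$ and suppose no atom $G$ has
$\|GTG\| = 1$. Then for any $\gamma > 0$ there are mutually orthogonal intervals
$E$ and $F$ such that $\delta_E(T) = 1$ and $T$ is $\gamma$-recurrent on $F$.
\end{lemma}

\begin{proof}
Choose $\gamma_0 > 0$ with $\gamma_0 + 2\sqrt{2\gamma_0} \leq \gamma/2$, and let
$k$ correspond to $\gamma_0$ in Theorem \ref{dichotomy}. Find an ordered
partition with $(1 - 1/k)\|E_iTE_i\|^2 < 1$ for all $i$. By Proposition
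\ref{maxprop}, $\delta_{E_i}(T) = 1$ for some $i$. Atoms of a subquotient are
atoms of $\Ac$, so we may pass to this subquotient and assume that
$$\|T\| \geq 1 \qquad\mbox{and}\qquad (1 - 1/k)\|T\|^2 < 1.$$
As $\delta(T) = 1$, alternative (i) fails for $T/\|T\|$. So (ii) holds, and
after dividing the contraction it provides by $\|T\|$, we have a contraction
$A \in \Ac$ and a unit vector $\eta$ such that $Y = AT$ is a contraction and
$\|Y\eta - \eta\| \leq \gamma_0$.

Lemma \ref{commut} gives $\|(YU - UY)\eta\|^2 \leq 2\gamma_0$ for every upper
$U$. Hence for any interval $F$,
$$\|FYF\eta - F\eta\| \leq \|(YF - FY)\eta\| + \|Y\eta - \eta\|
\leq \gamma/2.$$
Since $FYF = (FAF)(FTF)$, it follows that $T$ is $\gamma$-recurrent on every
interval $F$ with $\|F\eta\| \geq 1/2$.

There are two cases. Suppose first that some upper $U$ satisfies
$1/4 \leq \|U\eta\|^2 \leq 3/4$. Then $T$ is $\gamma$-recurrent on both $U$ and
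$U^\perp$. By Proposition \ref{maxprop} one of them can serve as $E$, and we let
$F$ be the other.

Otherwise every upper $U$ is either {\it heavy}, meaning $\|U\eta\|^2 > 3/4$, or
{\it light}, meaning $\|U\eta\|^2 < 1/4$. The meet of two heavy projections
carries mass greater than $1/2$, so it is heavy. Likewise the join of two light
projections is light. Let $V$ be the meet of all the heavy projections and let
$W$ be the join of all the light projections below $V$. These are limits of
monotone nets, so $\|V\eta\|^2 \geq 3/4$ and $\|W\eta\|^2 \leq 1/4$. Thus $T$ is
$\gamma$-recurrent on $F = V - W$. If $U$ is heavy then $UF = F$, and if $U$ is
light then $UV \leq W$ and $UF = 0$. So $F$ is an atom, and
$\delta_F(T) = \|FTF\| \neq 1$. Proposition \ref{maxprop}, applied to the
ordered partition $(V^\perp, F, W)$, shows that $V^\perp$ or $W$ can serve as
$E$.
\end{proof}

\begin{theo}\label{mainthm}
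Let $\Ac \subseteq \Bc(\Hc)$ be a weak* closed algebra which contains a masa.
Then for every $T \in \Ac$,
$$\max\{\rho(AT): A \in \Ac,\ \|A\| \leq 1\} = \dist(T, \rad\Ac) = \delta(T).$$
\end{theo}

\begin{proof}
By Proposition \ref{easy} and scaling, it is enough to assume $\delta(T) = 1$
and find a contraction $A \in \Ac$ with $\rho(AT) \geq 1$.

If some atom $G$ has $\|GTG\| = 1$, let $A = (GTG)^*$. This belongs to $\Ac$ by
Proposition \ref{full}. The compression of $AT$ to $G\Hc$ is positive and has
norm $1$, and compression is a homomorphism, so $\|(AT)^j\| \geq 1$ for all $j$.

If there is no such atom, apply Lemma \ref{split} with $\gamma = 1$ to get
intervals $E_1$ and $F_1$. The subquotient $E_1\Ac E_1$ again satisfies the
hypotheses of the lemma, and applying it there with $\gamma = 1/2$ gives
$E_2, F_2 \leq E_1$. Continuing in this way, we obtain mutually orthogonal
intervals $F_n$, contractions $A_n \in F_n\Ac F_n$, and unit vectors
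$\eta_n \in F_n\Hc$ with $\|A_nT\eta_n - \eta_n\| \leq 1/n$. The sum
$A = \sum A_n$ converges weak* to a contraction in $\Ac$. By Proposition
\ref{hered} we have $F_n(AT)^jF_n = (A_nTF_n)^j$, and so
$$\|(AT)^j\| \geq \|(A_nTF_n)^j\eta_n\|
\geq 1 - \frac{1}{n}\sum_{i=0}^{j-1}\|T\|^i.$$
Letting $n \to \infty$ shows that here too $\|(AT)^j\| \geq 1$ for all $j$. In
both cases $\rho(AT) \geq 1$.
\end{proof}

Hopenwasser's conjecture is the case $\delta(T) = 0$.

\begin{coro}\label{hop}
The Jacobson radical of any CSL algebra equals its Ringrose ideal.
\end{coro}

\begin{proof}
Let $\Lc$ be a CSL. Then $\Alg\Lc$ is weak* closed and contains every masa
that contains $\Lc$. Its invariant projections are exactly the members of
$\Lc$; this is the reflexivity theorem of Arveson \cite{A2}, extended to
nonseparable spaces by Davidson \cite{D}. If $T$ is in the radical then
$\delta(T) = 0$, so $T$ is a norm limit of operators $T - \sum E_iTE_i$, where
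the $E_i$ are the gaps in a finite chain in $\Lc$. Thus $T$ is in the Ringrose
ideal. The opposite inclusion holds because the radical is closed and contains
every nilpotent ideal.
\end{proof}

In a general Banach algebra, membership in the radical says nothing uniform
about the products $(AT)^n$, let alone about products in which $A$ varies from
one factor to the next. For our algebras it does.

\begin{coro}
Let $T \in \Ac$. The following are equivalent:
\smallskip

{\narrower{
\noindent (i) $T \in \rad\Ac$

\noindent (ii) $T$ is a norm limit of elements of nilpotent ideals of $\Ac$

\noindent (iii) $\sup\|A_1T\cdots A_nT\|^{1/n} \to 0$, where the supremum is
over contractions $A_1, \ldots, A_n \in \Ac$.

}}
\end{coro}

\begin{proof}
(i) $\Rightarrow$ (ii) follows from Theorem \ref{mainthm} and the proof of
Proposition \ref{easy}, and (iii) $\Rightarrow$ (i) is immediate. For (ii)
$\Rightarrow$ (iii), fix $\beta > 0$ and write $T = D + R$ where
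$\|D\| \leq \beta$ and $R$ lies in an ideal $\Nc$ with $\Nc^k = \{0\}$. When the
product is expanded, all terms with $k$ or more factors of $R$ vanish. So for
$n \geq k$,
$$\|A_1T\cdots A_nT\| \leq \sum_{j<k}\binom{n}{j}\|R\|^j\beta^{n-j},$$
and the $n$th root of the right side tends to $\beta$.
\end{proof}

Arveson \cite{A2} discovered that a weak* closed algebra containing a masa can
be strictly smaller than the CSL algebra $\Alg\Lat\Ac$ determined by its
invariant projections. Since $\delta(T)$ depends only on $T$ and on those
projections, the radical cannot detect this failure of synthesis.

\begin{coro}
Let $\Bc = \Alg\Lat\Ac$. Then $\rad\Ac = \Ac \cap \rad\Bc$, and the natural map
$\Ac/\rad\Ac \to \Bc/\rad\Bc$ is an isometry.
\end{coro}

\end{document}
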